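\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{{\it Remark}}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cg}{\mathcal{G}}
\newcommand{\Cp}{\mathcal{P}}
\newcommand{\Ct}{\mathcal{T}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[High order accuracy away from shocks]{High Order Accuracy Away from Shocks for a Shock-Capturing DG Method for Scalar Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a semidiscrete shock-capturing discontinuous Galerkin (DG) method of any degree $p\ge1$ for nonlinear scalar conservation laws keeps the order $p+\frac12$ away from shocks. The result holds in every space dimension, on unstructured quasi-uniform meshes, and for a class of fluxes that contains all nonaffine analytic ones. The error is measured in $L^2$ over the points whose backward characteristic stays at distance $h^\gamma$ from the singularities, for some $\gamma>0$. Nothing is assumed about the number, strength, shape or interaction of the shocks. The main step is a comparison principle: although the method is not monotone, its solution lies between two exact entropy solutions with slightly perturbed data. Both results are obtained with exponentially weighted test functions.
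\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega=(\R/\mathbb Z)^d$, $d\ge1$, and $T>0$. We study the Kruzhkov entropy solution of
\begin{subequations}\label{cl}
\begin{align}
\partial_tu+\dv f(u)&=0 &&\text{in }\Omega\times(0,T],\\
u(\cdot,0)&=u_0 &&\text{in }\Omega.
\end{align}
\end{subequations}
Let $I=[-M,M]$, where the bound $M$ is fixed in \eqref{M}, and let $\osc$ denote the essential oscillation. We work under the following assumptions.
\begin{enumerate}
\item[(A1)] $u_0\in L^\infty(\Omega)$, and $f:\R\to\R^d$ is smooth with bounded derivatives of every order $\ge1$.
\item[(A2)] There are a subspace $V\ne\{0\}$ of $\R^d$, a vector $\beta_0$ and $\vartheta\in(0,1]$ such that $f'(I)\subset\beta_0+V$ and
\[
\big|\{\xi\in I:\ |\tau+f'(\xi)\cdot n|\le s\}\big|\le Cs^\vartheta
\]
for all unit vectors $n\in V$, all $\tau\in\R$ and all $s>0$.
\item[(A3)] There is $\nu\in(0,1]$ such that, for all $x$ and all $s\in(0,1]$,
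\[
\int_{(x+V)\cap B(x,1)}\ \osc_{B(y,s)}u_0\ dy\le Cs^\nu .
\]
\end{enumerate}
Only the values of $f$ on $I$ matter, so the boundedness in (A1) is no restriction. For $V=\R^d$, (A2) is the genuine nonlinearity condition of \cite{LPT}. With a suitable $V$ it holds for every nonaffine real analytic flux (Section \ref{sec-ex}). Assumption (A3) holds for H\"older continuous data. It also holds for piecewise H\"older data that jump across finitely many compact $C^1$ hypersurfaces transversal to $V$.

Solutions of \eqref{cl} form shocks, and there every shock-capturing method makes errors of order one. High order methods are used in the expectation that these errors stay near the shocks. For systems this is false in general \cite{ES}. For scalar equations it is commonly observed, and it is plausible because characteristics run into shocks. The problem is to prove it.

The available theory covers the following situations. For globally smooth solutions, DG methods with monotone fluxes have order $p+\frac12$ \cite{ZS04}. For \emph{linear} equations, high order estimates away from layers and discontinuities are known \cite{Navert,JNP,Guzman,CG08,ZS14}. For nonlinear equations with shocks, shock-capturing finite element methods converge \cite{Szepessy,JJS}, with global $L^1$ rates that are below one and independent of $p$ \cite{CG96}. In one dimension, local estimates of at most first order follow from one-sided Lipschitz stability \cite{NT,TT}. The closest results we know are those for difference schemes built on discrete shock profiles \cite{EY,LY}. They are restricted to uniform one-dimensional grids and to solutions with a prescribed shock structure. To our knowledge, no estimate of arbitrary order away from nonlinear shocks has been proved for a shock-capturing method in several dimensions, nor for a DG method in one dimension. We prove such an estimate here.

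Our starting point is the weighted test function technique, in the form used by Chen, Li and Qiu \cite{CLQ} for convection-diffusion equations. The error is multiplied by $e^{-\psi}+\chi$, where $\psi$ increases along the flow, so that the convection term acquires a sign. The technique goes back to N\"avert \cite{Navert}; see also \cite{AM}. For \eqref{cl} the direction of the flow depends on the numerical solution. The sign is therefore available only where $u_h$ is already \emph{pointwise} close to $u$. For smooth solutions this closeness is obtained from a global high order bound and an inverse inequality. After a shock has formed, no such bound exists.

We obtain the closeness from a second use of exponential weights, in the doubled variables of Kruzhkov \cite{Kruzhkov}. One weight is exponential in $x-y$ and the other is exponential in $u_h(x)-v(y)$, where $v$ is an entropy solution. Doubling with smooth entropies was used for $L^1$ estimates in \cite{CG96}. With our weights, each discretization error is absorbed locally, up to an exponentially small remainder, and the outcome is a pointwise comparison principle. A decay estimate of De Giorgi type, due to Silvestre \cite{Silvestre}, then shows that the two barriers are uniformly close to $u$ where $u$ is smooth.

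Section 2 describes the method and states the results. Section 3 contains the auxiliary lemmas. The comparison principle is proved in Section 4 and the local error estimate in Section 5. Section 6 treats examples.

\section{Notation, DG method, and main results}

\subsection{Notation and the mesh}
Let $\Ct_h$ be a conforming, shape-regular and quasi-uniform simplicial mesh of $\Omega$ whose elements have diameter at most $h$. Fix $p\ge1$. Let $\Pi$ be the elementwise $L^2$ projection onto the polynomials $\Cp_p$ of degree at most $p$, and let $C_\Pi\ge 1$ bound its $L^\infty$ norm on each element. We put
\begin{equation}\label{M}
M=(1+2C_\Pi)\|u_0\|_{L^\infty(\Omega)}+2 .
\end{equation}
We write $\bar v_K$ for the mean of $v$ on $K$, $[v]$ for its jump across a face, and $\|\cdot\|_D$, $\|\cdot\|_{\infty,D}$ for the $L^2$ and $L^\infty$ norms on $D$.

The notation $A\lesssim B$ means $A\le CB$. The constant $C$, and the threshold implicit in ``$h$ small'', depend only on $d,T,M,f$, the mesh constants and the parameters of the method. In connection with Theorem \ref{thm-local} they may also depend on the constants in (A2), (A3) and on the number $N$ below.

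We use the standard properties of entropy solutions \cite{Kruzhkov,Dafermos}: continuity in time with values in $L^1_{\rm loc}$, order preservation, finite speed of propagation, and $L^1$ contraction on cones.

\subsection{The DG method}
Fix $\lambda>0$ with $\lambda\ge2\max_I|f'|$. If $a$ and $b$ are the inner and outer traces on $\partial K$ and $n$ is the outer normal, the Lax--Friedrichs flux is
\[
\widehat f=\tfrac12\big(f(a)+f(b)\big)\cdot n+\tfrac\lambda2(a-b).
\]
The approximation $u_h(t)$ is piecewise in $\Cp_p$. It satisfies $u_h(0)=\Pi u_0$ and
\begin{equation}\label{dg}
(\partial_tu_h,v)_K-(f(u_h),\nabla v)_K+\langle\widehat f,v\rangle_{\partial K}
+\sigma_K\,(u_h-\bar u_{h,K},v)_K=0
\end{equation}
for all $K\in\Ct_h$ and $v\in\Cp_p(K)$. With a fixed $\alpha\in(0,\frac12]$ and the elementwise residual $R_h=\dv f(u_h)-\Pi\dv f(u_h)$, the shock-capturing coefficient is
\begin{equation}\label{sigma}
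\sigma_K=h^{-\alpha}s_K,\qquad
s_K=\|R_h\|_{\infty,K}+h^{-1}\|[u_h]\|_{\infty,\partial K}.
\end{equation}
The method is local and conservative, and it uses no information about the position of shocks. It combines two known devices. A coefficient built from residuals and jumps, amplified by $h^{-\alpha}$, comes from Jaffr\'e, Johnson and Szepessy \cite{JJS}. Damping towards the cell mean, in place of a viscosity, is used by Lu, Liu and Shu \cite{LLS}. The system \eqref{dg} is an ordinary differential equation with locally Lipschitz right-hand side, so it has a unique solution as long as $u_h$ stays bounded.

\subsection{Comparison principle and local error estimate}
Let
\begin{equation}\label{delta}
\delta=h^{\gamma_0},\qquad \gamma_0=\frac{\alpha}{16(d+p+2)},
\end{equation}
and let $u^\pm$ be the entropy solutions with the initial data
\[
u_0^\pm(x)=u_0(x)\pm\Big(\delta+C_\Pi\osc_{B(x,3\delta)}u_0\Big).
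\]
Then $|u^\pm|\le M-1$ and $u^-\le u\le u^+$.

\begin{theorem}[Comparison principle]\label{thm-comp}
Assume {\rm(A1)}. For $h$ small, $u_h$ exists on $[0,T]$ and
\[
u^-(\cdot,t)\le u_h(\cdot,t)\le u^+(\cdot,t)\quad\text{a.e. in }\Omega,\qquad 0\le t\le T.
\]
\end{theorem}

In particular $\|(u-u_h)(t)\|_{L^1(\Omega)}\le\|u_0^+-u_0^-\|_{L^1(\Omega)}$, so under (A3) the method converges to the entropy solution. This global rate is poor. What we need is the pointwise form of the inequality.

\begin{definition}\label{def-good}
Let $t_*\in(0,T]$, $r\in(0,\frac14]$ and $N\ge1$. For $x_*\in\Omega$ and $\xi_*\in\R$ put
\[
z=x-x_*+(t_*-t)f'(\xi_*),\qquad U_r=\{(x,t):\ 0\le t\le t_*,\ |z|<r\}.
\]
The set $G(t_*,r,N)$ consists of the points $x_*$ for which there is $\xi_*$ such that $u$ is Lipschitz on $U_r$, $u(x_*,t_*)=\xi_*$, and $|D_x^ju|\le N$ on $U_r$ for $1\le j\le p+1$.
\end{definition}

The axis $z=0$ is the backward characteristic from $(x_*,t_*)$, and $u=\xi_*$ on it. The definition says nothing about $u$ outside the tube $U_r$.

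\begin{theorem}[Local error estimate]\label{thm-local}
Assume {\rm(A1)--(A3)} and let $\gamma=\gamma_0\nu\vartheta/(64d)$. For every $N\ge1$ there are $C$ and $h_0>0$ such that
\[
\|(u-u_h)(t_*)\|_{L^2(G(t_*,r,N))}\le Ch^{p+\frac12}
\]
for all $h\le h_0$, $t_*\in(0,T]$ and $h^\gamma\le r\le\frac14$.
\end{theorem}

This is the order known for globally smooth solutions on general meshes. For convex fluxes in one dimension, the condition on the characteristic is automatic.

\begin{corollary}\label{cor}
Let $d=1$, assume {\rm(A1)}, and let $f''>0$ on $I$ and $u_0\in C^{p+1}(\Omega)$. Let $t_*\in(0,T]$ and let $D$ be a compact set in a neighbourhood of which $u(\cdot,t_*)$ is Lipschitz. Then $\|(u-u_h)(t_*)\|_{L^2(D)}=O(h^{p+1/2})$.
\end{corollary}

\begin{remark}
The results concern the semidiscrete method \eqref{dg}, and the proofs use the damping term. We make no claim for the undamped DG method, for slope limiters or for time discretizations. The exponent $\gamma$ is small and we do not expect it to be sharp. Points whose characteristic issues from a singularity, as in a centred rarefaction wave, are not in $G(t_*,r,N)$.
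\end{remark}

\section{Auxiliary results}

Weighted test functions are not polynomials. The first lemma measures the resulting defect. We write $g=\widehat f-f(u_h)\cdot n$ on $\partial K$, with the inner trace of $u_h$.

\begin{lemma}\label{lem-id}
Suppose $|u_h|\le M$. Then $s_K\lesssim h^{-1}$ and $\sigma_K\lesssim h^{-3/2}$. For every continuous function $v$ on $K$,
\begin{equation}\label{id}
(\partial_tu_h+\dv f(u_h),v)_K+\langle g,v\rangle_{\partial K}+\sigma_K(u_h-\bar u_{h,K},v)_K=\Cg_K(v),
\end{equation}
where
\begin{equation}\label{G}
|\Cg_K(v)|\lesssim|K|\,s_K\inf_{P\in\Cp_p}\|v-P\|_{\infty,K}.
\end{equation}
Moreover, if $H\in C^1(\R)$ is nondecreasing, $Q'=Hf'$ and $a,b\in I$, then
\begin{multline}\label{face}
\big(Q(a)-Q(b)\big)\cdot n+\big(\widehat f-f(a)\cdot n\big)H(a)-\big(\widehat f-f(b)\cdot n\big)H(b)\\
\ge\tfrac\lambda4(a-b)\big(H(a)-H(b)\big).
\end{multline}
\end{lemma}

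\begin{proof}
The bounds on $s_K$ and $\sigma_K$ follow from the inverse inequality. By \eqref{dg} and integration by parts, the left side of \eqref{id} vanishes on $\Cp_p$. We may therefore replace $v$ by $v-\Pi v$, which gives
\[
\Cg_K(v)=(R_h,v-\Pi v)_K+\langle g,v-\Pi v\rangle_{\partial K}.
\]
Since $|g|\lesssim|[u_h]|$, we get \eqref{G}. The left side of \eqref{face} equals $\int_b^aH'(\xi)(\widehat f-f(\xi)\cdot n)\,d\xi$. For $\xi$ between $a$ and $b$, the number $\widehat f-f(\xi)\cdot n$ differs from $\frac\lambda2(a-b)$ by at most $\frac\lambda4|a-b|$.
\end{proof}

\begin{lemma}\label{lem-poly}
Let $P\in\Cp_p(K)$, $|P|\le M$, $x_1\in K$, $0<\ell\le1$, and $K'=x_1+\ell(K-x_1)$. Then $\osc_{K'}P\lesssim\ell$ and
\[
\int_{K'}\int_{K'}\big(P(x)-P(x')\big)^2dx\,dx'\gtrsim\ell^{2d+2p}|K|^2\big(\osc_KP\big)^2 .
\]
\end{lemma}

\begin{proof}
The first bound follows from $|\nabla P|\lesssim h^{-1}$. By equivalence of norms, the double integral is comparable to $|K'|^2(\osc_{K'}P)^2$. Inverse inequalities on $K'$ and Taylor expansion at $x_1$ give $\osc_KP\lesssim\ell^{-p}\osc_{K'}P$.
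\end{proof}

Where $u$ is smooth, the sensor $s_K$ is controlled by the error $e=u_h-u$ and its dissipation. Define
\begin{equation}\label{DE}
D_K=\|[u_h]\|_{\partial K}^2+\sigma_K\|e-\bar e_K\|_K^2,\qquad
E_K=\|e\|_K^2+h^{2p+1}|K| .
\end{equation}

\begin{lemma}\label{lem-sensor}
Suppose that at a given time $|u_h|\le M$ in $\Omega$ and $|D_x^ju|\le N$ on $K$ for $1\le j\le p+1$. Then
\[
|K|\,\|e\|_{\infty,K}^2\lesssim E_K,\qquad h\,s_K^2\,|K|\lesssim D_K+E_K .
\]
\end{lemma}

The proof is in Appendix A. The last lemma concerns exact solutions only. It is a version of the estimates in \cite{Silvestre}; Appendix B proves it in the form we need.

\begin{lemma}\label{lem-decay}
Assume {\rm(A2)} and put $\theta=\vartheta/(16d)$. Let $w$, with values in $I$, be an entropy solution on $V$ of $\partial_tw+(f'(w)-\beta_0)\cdot\nabla w=0$. Let $\zeta,t\in(0,1]$ and $[\kappa,\kappa+\zeta]\subset I$. There is $c>0$, independent of $w,\kappa,\zeta,t$, such that
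\[
\|(w(0)-\kappa)_+\|_{L^1(V)}\le c\,(\zeta^2t)^{1/\theta}\quad\Longrightarrow\quad w(t)\le\kappa+\zeta\ \text{ a.e.}
\]
\end{lemma}

\section{Proof of the comparison principle}

Put $\varepsilon=\delta^2$, $\ell=\delta^4$ and $J=2d+2p+1$. By \eqref{delta},
\begin{equation}\label{scale}
h^{\alpha/2}=\ell^{J+3}.
\end{equation}
The weight in space is
\[
\rho(z)=\sum_{j\in\mathbb Z^d}\exp\Big(-\sqrt{1+|z+j|^2/\varepsilon^2}\Big).
\]
It satisfies $|D^i\rho|\lesssim\varepsilon^{-i}\rho$ for $i=1,2$. With $|z|$ the distance on the torus, $\rho(z)\lesssim e^{-|z|/\varepsilon}$, and $\rho(z)\gtrsim1$ for $|z|\le2\varepsilon$.

The weight in the state variable is the convex function
\[
\eta(w)=\int_\R\eta''(c)(w-c)_+\,dc,\qquad
\eta''(c)=\begin{cases}\ell^{-1}e^{c/\ell},&c\le0,\\ \max\{\ell^{-1}e^{-c/\ell},\ell\},&c\ge0 .\end{cases}
\]
The floor $\ell$ in $\eta''$ makes the damping dissipate at all positive levels, while $\eta$ stays close to the Kruzhkov entropy $w_+$. The fluxes of $\eta(a-b)$ with respect to $a$ and to $b$ are
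\begin{align*}
q_1(a,b)&=\int_{c<a-b}\eta''(c)\big(f(a)-f(b+c)\big)\,dc,\\
q_2(a,b)&=\int_{c<a-b}\eta''(c)\big(f(a-c)-f(b)\big)\,dc .
\end{align*}
Indeed $\partial_aq_1=\eta'(a-b)f'(a)$ and $\partial_bq_2=-\eta'(a-b)f'(b)$.

\begin{lemma}\label{lem-eta}
Let $m(w)=\min\{1,e^{w/\ell}\}$. For $|w|\le2M$,
\begin{equation}\label{eta}
\ell m\lesssim\eta,\ \eta',\ \eta''\lesssim\ell^{-1}m,\qquad|\eta'''|\lesssim\ell^{-2}m .
\end{equation}
For $a,b\in I$,
\begin{equation}\label{mismatch}
|q_1(a,b)-q_2(a,b)|\lesssim\varepsilon\,\eta(a-b)+e^{-\varepsilon/\ell}.
\end{equation}
\end{lemma}

\begin{proof}
For $w\le0$ we have $\eta(w)=\ell e^{w/\ell}$. For $0\le w\le2M$ we have $\ell+w\le\eta\lesssim1$ and $1\le\eta'\lesssim1$. Also $|\eta'''|\le\eta''/\ell$ a.e. This proves \eqref{eta}.

Let $w=a-b$. Since
\[
f(a)-f(b+c)-f(a-c)+f(b)=\int_{b+c}^a\big(f'(\xi)-f'(\xi-c)\big)d\xi,
\]
we have $|q_1-q_2|\lesssim\int\eta''(c)\,|c|\,(w-c)_+dc$. For $w\ge0$ this integral is $\lesssim\ell(\ell+w)\le\ell\eta(w)$. For $w\le0$ it equals $(|w|+2\ell)\eta(w)$, and \eqref{mismatch} follows by distinguishing $|w|\le\varepsilon$ from $|w|>\varepsilon$.
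\end{proof}

The key estimate is an entropy inequality for $u_h$ whose only defect is a bounded multiple of the weighted entropy itself.

\begin{lemma}\label{lem-entropy}
Let $h$ be small and $|u_h|\le M$ at a given time. For all $y\in\Omega$ and $b\in I$, with $\rho=\rho(\cdot-y)$,
\begin{equation}\label{entropy}
\int_\Omega\rho\,\eta'(u_h-b)\,\partial_tu_h\,dx\le\int_\Omega q_1(u_h,b)\cdot\nabla\rho\,dx+C\int_\Omega\rho\,\eta(u_h-b)\,dx .
\end{equation}
\end{lemma}

\begin{proof}
Let $H(\xi)=\eta'(\xi-b)$. We take $v=\rho H(u_h)$ in \eqref{id}, write $H(u_h)\dv f(u_h)=\dv q_1(u_h,b)$, integrate by parts and sum over $K$. The face terms are nonnegative by \eqref{face}. It remains to show that
\begin{equation}\label{cell}
\Cg_K(v)-\sigma_K(u_h-\bar u_{h,K},v)_K\le C\int_K\rho\,\eta(u_h-b)\,dx .
\end{equation}
Put
\[
\rho_K=\min_K\rho,\qquad o_K=\osc_Ku_h,\qquad m_K=m\big(\max_Ku_h-b\big).
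\]
As $h\le\varepsilon$, we have $0\le\rho-\rho_K\lesssim h\varepsilon^{-1}\rho_K$ on $K$.

Apply Lemma \ref{lem-poly} at a maximum point of $u_h$ in $K$. On the range of $u_h$ over $K'$, the function $m(\cdot-b)$ is comparable to $m_K$. Hence \eqref{eta} gives
\begin{equation}\label{low1}
\int_K\eta(u_h-b)\,dx\gtrsim\ell^{d+1}m_K|K| .
\end{equation}
We also have
\[
(u_h-\bar u_{h,K},H(u_h))_K=\frac1{2|K|}\int_K\int_K\big(u_h(x)-u_h(x')\big)\big(H(u_h(x))-H(u_h(x'))\big)\,dx\,dx' .
\]
The integrand is nonnegative. Restricting it to $K'\times K'$ yields
\begin{equation}\label{low2}
(u_h-\bar u_{h,K},H(u_h))_K\gtrsim\ell^Jm_K\,o_K^2\,|K| .
\end{equation}

Two errors must be compared with these quantities. The first comes from the variation of the weight:
\[
\sigma_K\big|(u_h-\bar u_{h,K},(\rho-\rho_K)H(u_h))_K\big|\lesssim\rho_Km_K|K|\,\ell^{-2}\,h\sigma_Ko_K .
\]
The second is $\Cg_K(v)$. Let $\rho^1$ be the linear Taylor polynomial of $\rho$ at a point of $K$. The function
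\[
\rho^1H(\bar u_{h,K})+\rho_KH'(\bar u_{h,K})(u_h-\bar u_{h,K})
\]
belongs to $\Cp_p$. By \eqref{eta} and $\varepsilon^2=\ell$, it differs from $v$ by at most $C\rho_Km_K\ell^{-2}(h^2+o_K^2)$. So \eqref{G} gives
\[
|\Cg_K(v)|\lesssim\rho_Km_K|K|\,\ell^{-2}\,s_K(h^2+o_K^2).
\]
Now $s_K=h^\alpha\sigma_K$, $s_Kh^2\lesssim h$, and
\[
h\sigma_Ko_K\le h^{1/4}\sigma_Ko_K^2+h^{7/4}\sigma_K\lesssim h^{1/4}(\sigma_Ko_K^2+1).
\]
In view of \eqref{scale} and $\alpha\le\frac12$, both errors are at most
\[
C\ell^{J+1}\rho_Km_K|K|\,(\sigma_Ko_K^2+1).
\]
For small $h$, the part containing $\sigma_Ko_K^2$ is absorbed by $\rho_K\sigma_K$ times \eqref{low2}. The other part is bounded by \eqref{low1}. This proves \eqref{cell}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comp}]
Let $[0,t_1]\subset[0,T]$ be an interval on which $u_h$ exists and $|u_h|\le M$. Let $v$ be the entropy solution with the data
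\[
v_0(y)=\delta+\sup_{|x-y|\le\delta}u_h(x,0),
\]
so that $|v|\le M-1$. Define
\[
Z(t)=\int_\Omega\int_\Omega\rho(x-y)\,\eta\big(u_h(x,t)-v(y,t)\big)\,dx\,dy .
\]
For fixed $x$, the function $a(t)=u_h(x,t)$ is $C^1$, and $b\mapsto\eta(a-b)$ is a convex entropy with flux $q_2(a,b)$. Hence, in the sense of distributions in $t$,
\[
\frac d{dt}\int_\Omega\rho\,\eta(a-v)\,dy\le\int_\Omega\rho\,\eta'(a-v)\,a'\,dy+\int_\Omega q_2(a,v)\cdot\nabla_y\rho\,dy .
\]
To see this, freeze $a$ on the intervals of a partition, use the entropy inequality of $v$ on each of them, and refine the partition.

We integrate over $x$ and use \eqref{entropy} with $b=v(y,t)$. Since $\nabla_y\rho=-\nabla_x\rho$, the bound \eqref{mismatch} gives
\[
Z'\le CZ+\int_\Omega\int_\Omega(q_1-q_2)\cdot\nabla_x\rho\,dx\,dy\le CZ+C\varepsilon^{-1}e^{-\varepsilon/\ell}.
\]
At $t=0$ we have $\eta\le e^{-\delta/\ell}$ if $|x-y|\le\delta$, and $\rho\lesssim e^{-\delta/\varepsilon}$ otherwise. Gronwall's lemma yields
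\begin{equation}\label{Z}
Z(t)\lesssim e^{-1/\delta},\qquad0\le t\le t_1 .
\end{equation}

Suppose that $u_h(x_1,t)>\esssup_{B(x_1,\delta)}v(\cdot,t)$ for some $x_1$ in an element $K$. Let $K'$ be as in Lemma \ref{lem-poly}. For $x\in K'$ and a.e. $y\in B(x_1,\varepsilon)$ we have $u_h(x,t)-v(y,t)\ge-C\ell$ and $\rho\gtrsim1$. Thus $Z(t)\gtrsim\ell^{d+1}h^d\varepsilon^d$, which contradicts \eqref{Z} for small $h$. Therefore
\begin{equation}\label{sup}
u_h(x,t)\le\esssup_{B(x,\delta)}v(\cdot,t).
\end{equation}
The definition of $C_\Pi$ and $h\le\delta$ give $v_0(\cdot+z)\le u_0^+$ for $|z|\le\delta$. By order preservation, $v(\cdot+z,t)\le u^+(\cdot,t)$ for these $z$. So \eqref{sup} implies $u_h\le u^+$ a.e.

The lower bound follows by replacing $u$ with $-u$ and $f(\xi)$ with $-f(-\xi)$, which preserves the form of the method. In particular $|u_h|\le M-1$ on $[0,t_1]$. By continuation, we may take $t_1=T$.
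\end{proof}

\section{Proof of the local error estimate}

Throughout this section $x_*\in G(t_*,r,N)$ with $r\ge h^\gamma$, and $z$, $U_r$ are as in Definition \ref{def-good}.

\subsection{Pointwise control in the tube}

\begin{lemma}\label{lem-point}
Fix $a\in(0,1)$. For $h$ small, depending also on $a$, we have $|u_h-u|\le ar$ a.e. in $U_{r/2}$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm-comp} and symmetry, it suffices to prove $u^+-u\le ar$. Fix $(x_1,t_1)\in U_{r/2}$ and put
\[
\varrho=c_1ar,\qquad t_0=(t_1-\varrho)_+,\qquad B=B\big(x_1,(1+\max_I|f'|)\varrho\big).
\]
Let $2B$ be the concentric ball of twice the radius. We choose $c_1$ so small that $2B\times[t_0,t_1]\subset U_r$ and $u$ varies by at most $ar/4$ on this set. With $\kappa=u(x_1,t_1)+ar/4$, it is enough to show
\begin{equation}\label{claim}
u^+(\cdot,t_1)\le\kappa+ar/4\quad\text{a.e. in }B(x_1,\varrho).
\end{equation}

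If $t_0=0$, then $u_0^+\le\kappa+C\delta$ on $B$. As $\delta/r\to0$, finite speed of propagation gives \eqref{claim}.

Let $t_0>0$. In the frame moving with velocity $\beta_0$, equation \eqref{cl} contains only derivatives along $V$. By uniqueness, the restriction of an entropy solution to almost every translate of $V$ is the entropy solution on that translate. The $L^1$ contraction on cones and (A3) therefore give, for almost every translate $V'$,
\[
\int_{V'\cap B}\big(u^+(t_0)-\kappa\big)_+\le\int_{V'\cap B}(u^+-u)(t_0)\lesssim\delta^\nu .
\]
Let $w$ be the entropy solution on $\R^d$ which at time $t_0$ equals $u^+(t_0)$ on $B$ and $\kappa$ elsewhere. It agrees with $u^+$ on $B(x_1,\varrho)$ at time $t_1$. By the choice of $\gamma$,
\[
\delta^\nu=h^{4\gamma/\theta}\le h^{\gamma/\theta}r^{3/\theta}.
\]
So, for small $h$, Lemma \ref{lem-decay} applies to $w$ on almost every translate, with $\zeta=ar/4$ and elapsed time $\varrho$. This proves \eqref{claim}.
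\end{proof}

\subsection{The weighted estimate}
Let $\Lambda=2N\max_I|f''|$ and $\psi=e^{\Lambda t}|z|$. The counterpart of the condition $\beta\cdot\nabla\psi>0$ in \cite{CLQ} is
\begin{equation}\label{escape}
\partial_t\psi+f'(\xi)\cdot\nabla\psi\ge e^{\Lambda t}\big(\Lambda|z|-|f'(\xi)-f'(\xi_*)|\big)\ge0
\end{equation}
for all $\xi\in I$ with $|\xi-\xi_*|\le2N|z|$. We use the weight
\[
\varphi=\Big(\exp\big(-h^{-1/4}(\psi-r/8)_+\big)-\chi\Big)_+,\qquad\chi=\exp(-h^{-1/4}r/8).
\]
It vanishes for $\psi\ge r/4$ and equals $1-\chi$ for $\psi\le r/8$. As $\gamma\le\frac18$, the number $\chi$ is smaller than any power of $h$. The logarithm of $\varphi+\chi$ has Lipschitz constant $\lesssim h^{-1/4}$ in $x$. Hence, with $\varphi_K=\min_K\varphi$,
\begin{equation}\label{phi}
0\le\varphi-\varphi_K\lesssim h^{3/4}(\varphi_K+\chi)\quad\text{on }K .
\end{equation}

\begin{lemma}\label{lem-weight}
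For $h$ small and a.e. $t\in(0,t_*)$, the error $e=u_h-u$ satisfies
\[
\frac d{dt}\int_\Omega\varphi e^2\,dx\lesssim\int_\Omega\varphi e^2\,dx+h^{2p+1}r^d .
\]
\end{lemma}

\begin{proof}
All sums below run over the elements that meet the support of $\varphi(\cdot,t)$. These lie in $U_{r/2}$, where $u$ is smooth. Let $q=\int_u^{u_h}(\xi-u)f'(\xi)\,d\xi$ be the relative entropy flux \cite{Dafermos}. On each element,
\[
e\,\big(\partial_tu_h+\dv f(u_h)\big)=\tfrac12\partial_t(e^2)+\dv q+\big(f(u_h)-f(u)-f'(u)e\big)\cdot\nabla u .
\]
We take $v=\varphi e$ in \eqref{id}, sum over $K$, and use \eqref{face} with $H(\xi)=\xi-u$. This gives
\begin{multline}\label{energy}
\frac12\frac d{dt}\int_\Omega\varphi e^2+\frac\lambda8\sum_K\varphi_K\|[u_h]\|_{\partial K}^2+\sum_K\sigma_K(u_h-\bar u_{h,K},\varphi e)_K\\
\le\int_\Omega\big(\tfrac12e^2\partial_t\varphi+q\cdot\nabla\varphi\big)+C\int_\Omega\varphi e^2+\sum_K\Cg_K(\varphi e).
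\end{multline}

The first integrand on the right equals
\[
\int_u^{u_h}(\xi-u)\big(\partial_t\varphi+f'(\xi)\cdot\nabla\varphi\big)\,d\xi .
\]
Where $\varphi$ is not locally constant, we have $|z|\ge ar$ with $a=e^{-\Lambda T}/8$. There Lemma \ref{lem-point} gives $|e|\le|z|$. Since $|u-\xi_*|\le N|z|$, every $\xi$ between $u$ and $u_h$ satisfies $|\xi-\xi_*|\le2N|z|$. As $\varphi$ is a nonincreasing function of $\psi$, \eqref{escape} shows that the integrand is nonpositive.

For the damping term, note that $u_h-\bar u_{h,K}=(e-\bar e_K)+O(h)$. With \eqref{phi},
\begin{multline*}
\sigma_K(u_h-\bar u_{h,K},\varphi e)_K\ge\varphi_K\sigma_K\|e-\bar e_K\|_K^2\\
-C(\varphi_K+\chi)\Big(h\sigma_K|K|^{1/2}+h^{3/4}\sigma_K\|e-\bar e_K\|_K\Big)\|e\|_K .
\end{multline*}
We have $h\sigma_K\le h^{1/2}s_K$ because $\alpha\le\frac12$, and $h^{3/4}\sigma_K\lesssim\sigma_K^{1/2}$. By Lemma \ref{lem-sensor}, the last line is bounded in modulus by
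\begin{equation}\label{err}
C(\varphi_K+\chi)(D_K+E_K)^{1/2}E_K^{1/2}.
\end{equation}

For the last term of \eqref{energy}, we approximate $\varphi e$ by $\varphi_K(u_h-\Pi u)\in\Cp_p$. Then \eqref{G} and \eqref{phi} give
\[
|\Cg_K(\varphi e)|\lesssim(\varphi_K+\chi)\,|K|\,s_K\big(h^{p+1}+h^{3/4}\|e\|_{\infty,K}\big).
\]
By Lemma \ref{lem-sensor}, this is also bounded by \eqref{err}.

The left side of \eqref{energy} now controls $\sum_K\varphi_KD_K$. By Young's inequality it absorbs the terms \eqref{err}, up to $C\sum_K\varphi_KE_K$ and the terms with the factor $\chi$. The latter sum to $O(\chi h^{-2})$, which is $O(h^{2p+1}r^d)$. Finally, $\sum_K\varphi_KE_K\lesssim\int_\Omega\varphi e^2+h^{2p+1}r^d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-local}]
At $t=0$ we have $|e|\lesssim h^{p+1}$ on the support of $\varphi$. Lemma \ref{lem-weight} and Gronwall's lemma give, with $a=e^{-\Lambda T}/8$,
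\[
\|e(t_*)\|_{B(x_*,ar)}^2\lesssim h^{2p+1}r^d .
\]
Choose a maximal $ar$-separated subset of $G(t_*,r,N)$. It has $O(r^{-d})$ points, and the balls of radius $ar$ around them cover $G(t_*,r,N)$. Summing over these balls finishes the proof.
\end{proof}

\section{Examples}\label{sec-ex}

\subsection*{Analytic fluxes}
Let $f$ be real analytic near $I$ and not affine, and let $V$ be the span of $f''(I)$. For a unit vector $n\in V$, the analytic function $f'\cdot n$ is not constant. By compactness there are $L\ge2$ and $c>0$ such that
\[
\sum_{j=2}^L|f^{(j)}(\xi)\cdot n|\ge c\qquad\text{for all }\xi\in I\text{ and all such }n .
\]
The sublevel set estimate for functions with a nonvanishing derivative gives (A2) with $\vartheta=1/(L-1)$. This covers the Burgers flux $\frac12u^2(1,\dots,1)$, for which $V$ is a line, as well as the Buckley--Leverett flux and the nonconvex flux $(\sin u,\cos u)$.

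\subsection*{Compressive shocks}
Suppose that the spatial derivatives of $u$ up to order $p+1$ are bounded outside a closed set $\Sigma\subset\Omega\times[0,T]$. Suppose also that the backward characteristic from any point at distance $s$ from $\Sigma$ stays at distance at least $cs$ from $\Sigma$. Then Theorem \ref{thm-local}, with $r=h^\gamma$, gives the order $p+\frac12$ on the whole complement of a $Ch^\gamma$-neighbourhood of $\Sigma$.

\subsection*{Convex fluxes in one dimension}

\begin{proof}[Proof of Corollary \ref{cor}]
Assumptions (A2) and (A3) hold with $V=\R$ and $\vartheta=\nu=1$. Let $u(\cdot,t_*)$ be Lipschitz on an open interval $W$. The backward characteristics from $W$ are straight lines which reach $t=0$ and along which $u$ is constant \cite[Chapter XI]{Dafermos}.

Put $X_t(y)=y+tf'(u_0(y))$. The foot $y(x)=x-t_*f'(u(x,t_*))$ is Lipschitz on $W$, and $X_{t_*}(y(x))=x$. The feet are ordered, so $X_{t_*}'\ge c>0$ on $y(W)$. For $0\le t\le t_*$ it follows that
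\[
X_t'=1-\frac t{t_*}+\frac t{t_*}X_{t_*}'\ge\min\{1,c\}.
\]
Thus $u(\cdot,t)=u_0\circ X_t^{-1}$ has bounded derivatives up to order $p+1$ in the region swept by these characteristics. By compactness, $D\subset G(t_*,r,N)$ for some fixed $r$ and $N$, and Theorem \ref{thm-local} applies.
\end{proof}

\section*{Appendix A. Proof of Lemma \ref{lem-sensor}}

Let $P=u_h-\Pi u\in\Cp_p(K)$, so that $e=P+O(h^{p+1})$. The inverse inequality for $P$ gives the first assertion. With $o=\|P-\bar P_K\|_{\infty,K}$, it also gives
\[
o^2|K|\lesssim\|e-\bar e_K\|_K^2+h^{2p+2}|K| .
\]
Since $[u_h]$ is a polynomial on each face, $h^{-1}|K|\,\|[u_h]\|_{\infty,\partial K}^2\lesssim\|[u_h]\|_{\partial K}^2$. It remains to treat $R=\|R_h\|_{\infty,K}$.

Put $\tilde u=u+\bar P_K$. Then
\[
|u_h-\tilde u|+h|\nabla(u_h-\tilde u)|\lesssim o+h^{p+1},\qquad\osc_Ku_h\lesssim o+h .
\]
We split
\begin{align*}
\dv f(u_h)={}&\dv f(\tilde u)+f'(\bar u_{h,K})\cdot\nabla(u_h-\tilde u)\\
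&+\big(f'(u_h)-f'(\tilde u)\big)\cdot\nabla\tilde u+\big(f'(u_h)-f'(\bar u_{h,K})\big)\cdot\nabla(u_h-\tilde u).
\end{align*}
Each of the first two terms is within $O(h^p)$ of $\Cp_p$. The last two are $O(h^p+o+o^2/h)$. Hence $R\lesssim h^p+o+o^2/h$. Multiplying by $hR$ and using Young's inequality, we obtain
\[
hR^2\lesssim h^{2p+1}+ho^2+Ro^2 .
\]
Since $R\le\sigma_K$ and $R\lesssim h^{-1}$, the bound on $o^2|K|$ yields $hR^2|K|\lesssim D_K+E_K$. \qed

\section*{Appendix B. Proof of Lemma \ref{lem-decay}}

We combine De Giorgi's iteration with velocity averaging, following the ideas of \cite{Silvestre,LPT}. Put $\beta(\xi)=f'(\xi)-\beta_0$. By the kinetic formulation \cite{LPT}, the function $F=\mathbf 1_{\{w>\xi\}}$ satisfies
\[
\partial_tF+\beta(\xi)\cdot\nabla F=\partial_\xi\mu
\]
for a measure $\mu\ge0$. Define
\[
\kappa_n=\kappa+\zeta(1-2^{-n}),\qquad t_n=t(1-2^{-n}),\qquad Y_n=\|(w(t_n)-\kappa_n)_+\|_{L^1(V)} .
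\]
The sequence $Y_n$ is nonincreasing, and we may assume $0<Y_n\le1$. Fix $n$, put $A=2^n/\zeta$, and work on $\mathcal Q=V\times[t_n,t_{n+1}]$. The entropy inequalities give $\|(w(s)-\kappa_n)_+\|_{L^1(V)}\le Y_n$ for $s\ge t_n$, and $\mu(\mathcal Q\times(\kappa_n,M])\lesssim Y_n$.

Let $S=\{w>\kappa_{n+1}\}\cap\mathcal Q$, so that $|S|\lesssim AY_n$. Choose $\omega\in C_c^\infty(\kappa_n,\kappa_{n+1})$ with $\int\omega=1$, $0\le\omega\lesssim A$ and $|\omega'|\lesssim A^2$. The average $\bar F=\int\omega F\,d\xi$ equals $1$ on $S$, and $\|\bar F(s)\|_{L^1(V)}\lesssim AY_n$.

With Littlewood--Paley projections in $x$, write $\mathbf 1_S=P_{\le j_0}\mathbf 1_S+\sum_{j>j_0}b_j$, where $b_j=P_j\mathbf 1_S$ and $j_0\ge0$. Then $|S|=\int_{\mathcal Q}\bar F\mathbf 1_S$, and
\[
\Big|\int_{\mathcal Q}\bar F\,P_{\le j_0}\mathbf 1_S\Big|\le\|P_{\le j_0}\bar F\|_{L^\infty}|S|\lesssim A^22^{dj_0}Y_n^2 .
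\]
For $j>j_0$, put $\tau_j=2^{3j/4}$ and
\[
\Psi_j(x,s,\xi)=\omega(\xi)\int_0^\infty e^{-\tau_js'}\,b_j\big(x+s'\beta(\xi),s+s'\big)\,ds' .
\]
Then $\omega b_j=\tau_j\Psi_j-(\partial_s+\beta\cdot\nabla)\Psi_j$. From $|b_j|\lesssim1$ and $|\nabla b_j|\lesssim2^j$ we get $|\Psi_j|+|\partial_\xi\Psi_j|\lesssim A^22^{-j/2}$. Testing the kinetic equation with $\Psi_j$, and including the terms at $t_n$ and $t_{n+1}$, we find
\[
\Big|\int_{\mathcal Q}\int F\,(\partial_s+\beta\cdot\nabla)\Psi_j\,d\xi\Big|\lesssim A^22^{-j/2}Y_n .
\]
Splitting $I$ dyadically according to the size of $|\tau+\beta(\xi)\cdot k|$, we obtain from (A2)
\[
\int_I\frac{\tau_j^2\,d\xi}{\tau_j^2+(\tau+\beta(\xi)\cdot k)^2}\lesssim2^{-j\vartheta/4}
\]
for all $\tau\in\R$ and all $k\in V$ with $|k|\simeq2^j$. By Plancherel's theorem in $(x,s)$, we have $\|\tau_j\Psi_j\|_{L^2}\lesssim A2^{-j\vartheta/8}|S|^{1/2}$. The $L^2$ norm of $F$ on $\mathcal Q\times(\kappa_n,M]$ is at most $Y_n^{1/2}$. Summing over $j$ gives
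\[
|S|\lesssim A^2\big(2^{dj_0}Y_n^2+2^{-j_0\vartheta/8}Y_n\big).
\]
With $2^{j_0}\simeq Y_n^{-1/(2d)}$, this becomes $|S|\lesssim A^2Y_n^{1+\theta}$.

The norm $\|(w(s)-\kappa_{n+1})_+\|_{L^1(V)}$ does not increase in $s$. Averaging it over $[t_n,t_{n+1}]$, we conclude that
\[
Y_{n+1}\le\frac{2M|S|}{t_{n+1}-t_n}\le C\,8^n(\zeta^2t)^{-1}Y_n^{1+\theta}.
\]
If $Y_0\le c(\zeta^2t)^{1/\theta}$ with $c$ small, induction gives $Y_n\le8^{-n/\theta}Y_0$. Since $\|(w(t)-\kappa-\zeta)_+\|_{L^1(V)}\le Y_n$ for every $n$, the lemma follows. \qed

\begin{thebibliography}{99}

\bibitem{AM} B. Ayuso and L. D. Marini, Discontinuous Galerkin methods for advection-diffusion-reaction problems, SIAM J. Numer. Anal. 47 (2009).

\bibitem{CLQ} H. Chen, J. Li and W. Qiu, Robust a posteriori error estimates for HDG method for convection-diffusion equations, arXiv:1406.2163.

\bibitem{CG96} B. Cockburn and P.-A. Gremaud, Error estimates for finite element methods for scalar conservation laws, SIAM J. Numer. Anal. 33 (1996).

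\bibitem{CG08} B. Cockburn and J. Guzm\'an, Error estimates for the Runge--Kutta discontinuous Galerkin method for the transport equation with discontinuous initial data, SIAM J. Numer. Anal. 46 (2008).

\bibitem{Dafermos} C. M. Dafermos, Hyperbolic Conservation Laws in Continuum Physics, 4th ed., Springer, 2016.

\bibitem{ES} B. Engquist and B. Sj\"ogreen, The convergence rate of finite difference schemes in the presence of shocks, SIAM J. Numer. Anal. 35 (1998).

\bibitem{EY} B. Engquist and S.-H. Yu, Convergence of Lax--Wendroff scheme for piecewise smooth solutions with shocks, IMA preprint.

\bibitem{Guzman} J. Guzm\'an, Local analysis of discontinuous Galerkin methods applied to singularly perturbed problems, J. Numer. Math. 14 (2006).

\bibitem{JJS} J. Jaffr\'e, C. Johnson and A. Szepessy, Convergence of the discontinuous Galerkin finite element method for hyperbolic conservation laws, Math. Models Methods Appl. Sci. 5 (1995).

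\bibitem{JNP} C. Johnson, U. N\"avert and J. Pitk\"aranta, Finite element methods for linear hyperbolic problems, Comput. Methods Appl. Mech. Engrg. 45 (1984).

\bibitem{Kruzhkov} S. N. Kruzhkov, First order quasilinear equations in several independent variables, Mat. Sb. 81 (1970).

\bibitem{LPT} P.-L. Lions, B. Perthame and E. Tadmor, A kinetic formulation of multidimensional scalar conservation laws and related equations, J. Amer. Math. Soc. 7 (1994).

\bibitem{LY} T.-P. Liu and S.-H. Yu, Continuum shock profiles for discrete conservation laws I, II, Comm. Pure Appl. Math. 52 (1999).

\bibitem{LLS} J. Lu, Y. Liu and C.-W. Shu, An oscillation-free discontinuous Galerkin method for scalar hyperbolic conservation laws, SIAM J. Numer. Anal. 59 (2021).

\bibitem{Navert} U. N\"avert, A finite element method for convection-diffusion problems, Ph.D. thesis, Chalmers University of Technology, 1982.

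\bibitem{NT} H. Nessyahu and E. Tadmor, The convergence rate of approximate solutions for nonlinear scalar conservation laws, SIAM J. Numer. Anal. 29 (1992).

\bibitem{Silvestre} L. Silvestre, Oscillation properties of scalar conservation laws, Comm. Pure Appl. Math. 72 (2019).

\bibitem{Szepessy} A. Szepessy, Convergence of a shock-capturing streamline diffusion finite element method for a scalar conservation law in two space dimensions, Math. Comp. 53 (1989).

\bibitem{TT} E. Tadmor and T. Tang, Pointwise error estimates for scalar conservation laws with piecewise smooth solutions, SIAM J. Numer. Anal. 36 (1999).

\bibitem{ZS04} Q. Zhang and C.-W. Shu, Error estimates to smooth solutions of Runge--Kutta discontinuous Galerkin methods for scalar conservation laws, SIAM J. Numer. Anal. 42 (2004).

\bibitem{ZS14} Q. Zhang and C.-W. Shu, Error estimates for the third order explicit Runge--Kutta discontinuous Galerkin method for a linear hyperbolic equation in one-dimension with discontinuous initial data, Numer. Math. 126 (2014).

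\end{thebibliography}

\end{document}
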